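\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\gF}{\mathfrak F}
\newcommand{\bfe}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\bfv}{\mathbf v}
\newcommand{\db}{\bar\partial}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\rk}{rank}

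\title[A numerical boundedness criterion]{A numerical boundedness criterion for sheaves on families of compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A set of torsion-free sheaves on the fibres of a smooth family of compact K\"ahler manifolds is bounded if and only if its ranks and maximal slopes are bounded above and its degrees are bounded below. For such sheaves this removes the domination hypothesis from Toma's boundedness criterion. In particular, semistable torsion-free sheaves with fixed Chern character on a compact K\"ahler manifold of any dimension form a bounded set.
\end{abstract}

\maketitle

\section{Introduction}

Two boundedness theorems underlie the construction of moduli spaces of sheaves on projective varieties. Grothendieck's criterion \cite{Gro} bounds the quotients of a given sheaf in terms of their Hilbert polynomials. Maruyama's theorem \cite{Mar}, see also \cite{Lan}, needs no given sheaf: it bounds torsion-free sheaves in terms of their Hilbert polynomials and maximal slopes. Toma introduced a notion of boundedness in complex geometry and proved the analogue of Grothendieck's criterion, first on compact K\"ahler manifolds \cite{Tom16} and then on relative analytic spaces \cite{Tom21}. It says that a set of sheaves is bounded exactly when its degrees are bounded above and it is \emph{dominated}, that is, consists of quotients of the members of some bounded set. Without an ample line bundle there is no evident way to dominate a set of stable sheaves, so the criterion does not by itself bound them.

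In this paper we replace domination by a numerical condition. Our main result, Theorem \ref{thm:main}, concerns torsion-free sheaves on the fibres of a smooth proper family of K\"ahler manifolds of arbitrary dimension $n$. It states that a set of such sheaves is bounded if and only if, locally over the base, the ranks and the maximal slopes are bounded above and the degrees are bounded below. For reflexive sheaves only the degrees in dimensions $n-1$ and $n-2$ are needed (Theorem \ref{thm:reflexive}). Thus Maruyama's theorem holds on every compact K\"ahler manifold, uniformly in the complex structure and in the K\"ahler class.

Boundedness of semistable sheaves for arbitrary K\"ahler classes on a \emph{projective} manifold was proved by Greb and Toma \cite[Proposition 6.3]{GT}. The closest earlier result is that of Zhou \cite[Theorem 1.4]{Zho}, who recently settled the case of a fixed compact K\"ahler \emph{surface}, using bubble trees, $L^2$-estimates and Douady's deformation theory. He also reports work in progress by Teleman and Toma on that result. We know of no earlier general result for non-projective manifolds of dimension at least three. Our theorem does not cover singular fibres, torsion sheaves, or degree systems not given by K\"ahler forms. In those cases we have nothing to add to \cite{Tom21}, whose criterion we use in our final reduction.

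Like Zhou, we start from Hermite--Einstein metrics, but we use them only to make stable reflexive sheaves converge outside a closed set $Z$ of real codimension four. The difficulty is that a bundle on the complement of a neighbourhood of $Z$ may have infinitely many moduli. We therefore record, together with the transition matrices, a Chern--Simons primitive of the second Chern character form. A residue formula shows that these data determine \emph{holomorphically} the polynomial cutting out the jumping discs of a local fibration. This polynomial serves as a denominator, and Cauchy's formula then expresses the data on a large region holomorphically in terms of the data on a smaller one. Since restriction is a compact operator, finitely many parameters suffice.

Several ingredients are borrowed. The description of bundles by Birkhoff factorization along a family of lines goes back to Atiyah and Donaldson \cite{Ati,Don}. The residue formula is a variant of formulas of Widom and of Gohberg--Sigal \cite{Wid,GS}. The extension of $GL_r(\cO)$ by $2$-forms is the Polyakov--Wiegmann extension, familiar from chiral differential operators \cite{GMS}. Finite dimensionality by means of a compact operator is Douady's method \cite{Dou}, and the use of power sums is modelled on Barlet's construction of the cycle space \cite{Bar}.

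The paper is organized as follows. Section \ref{sec:prelim} recalls Toma's results and sets up a language for holomorphic dependence on parameters. Section \ref{sec:framings} introduces the Chern--Simons data and Section \ref{sec:discs} contains the local computations. Finite dimensionality is proved in Section \ref{sec:finite}. The boundedness criteria are stated and proved in Section \ref{sec:bounded}, and the last section gives applications to semistable sheaves and their moduli.

\section{Preliminaries}\label{sec:prelim}

\subsection{Degrees and bounded sets}

Throughout, $X\to S$ is a proper holomorphic submersion of complex manifolds with connected fibres $X_s$ of dimension $n\ge2$. The fibres carry K\"ahler forms $\omega_s$ depending smoothly on $s$. For a coherent sheaf $F$ on $X_s$ put
$$\deg_jF=\int_{X_s}\ch(F)\Td(X_s)\,\omega_s^j,\qquad \mu(F)=\frac1{\rk F}\int_{X_s}c_1(F)\,\omega_s^{n-1},$$
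the latter when $\rk F>0$. If $\dim F\le j$, then $\deg_jF\ge0$ is the volume of the $j$-cycle of $F$. For torsion-free $F$, the largest slope of a non-zero subsheaf is denoted $\mu_{\max}(F)$. Unless otherwise stated, stability means slope stability.

Let $\gF$ be a set of isomorphism classes of coherent sheaves on the fibres, and let $\gF_L$ be its part over a subset $L\subset S$. A function on $\gF$ is \emph{locally bounded} (above, below) if it is so on $\gF_L$ for every compact $L$.

\begin{Def}[{\cite[Section 5]{Tom21}}]
The set $\gF$ is \emph{bounded} if for every compact $L\subset S$ there are a complex space $T$ over $S$, a compact subset of $T$, and a coherent sheaf on $X_T=X\times_ST$ whose fibres over that compact set include all members of $\gF_L$.
\end{Def}

We use the following results of \cite[Section 5]{Tom21}.

\begin{Th}[Toma]\label{thm:toma}
\begin{enumerate}
\item Kernels, cokernels and images of morphisms between members of bounded sets form bounded sets. So do extensions and tensor products.
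\item A set is bounded if and only if it is dominated and its degrees are locally bounded above. The degrees are then locally bounded.
\item If $\deg_n$ and $\deg_{n-1}$ are locally bounded above on a dominated set, they are also locally bounded below.
\end{enumerate}
\end{Th}

The duals of the members of a bounded set also form a bounded set. Indeed, let $\cE$ be coherent on $X_T$ with $T$ reduced. Outside a nowhere dense analytic subset of $T$, the sheaf $\cE$ and the sheaves $\mathcal Ext^q(\cE,\cO)$, $q\le n$, are flat, so dualizing commutes with restriction to fibres. One concludes by noetherian induction near the given compact set.

\subsection{Analytic dependence on parameters}

Let $I$ be a set with a filter. Limits are taken along the filter, and ``for almost all $i$'' means for all $i$ in some member of it. Fix points $s_i\to s_\infty$ of $S$, and write $X_i$, $X_\infty$ for the corresponding fibres.

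A \emph{chart} is an $S$-isomorphism of an open subset of $X$ with a product $V\times S'$, where $V\subset\C^n$ and $S'$ is a neighbourhood of $s_\infty$. It identifies $V$ with an open subset of $X_i$ for almost all $i$. A family of objects $u_i$ on the $X_i$ is \emph{defined near} a compact set $C\subset X_\infty$ if there is a neighbourhood $N$ of $C$ in $X$ such that $u_i$ is defined on $N\cap X_i$ for almost all $i$. We often omit the index $i$. We write $\cO^b(V)$ for the Banach space of bounded holomorphic functions on $V$.

\begin{Def}
A \emph{system of parameters} $\sigma$ is a set of convergent families indexed by $I$, each with values in a complex Banach space. It always contains $(s_i)$. A family $(u_i)$ in a Banach space is \emph{$\sigma$-analytic} if
$$u_i=\Psi(\sigma_i^1,\dots,\sigma_i^m)\quad\text{for almost all }i,$$
where $\sigma^1,\dots,\sigma^m\in\sigma$ and $\Psi$ is holomorphic near their limit. A family of holomorphic functions defined near $x\in X_\infty$ is \emph{$\sigma$-analytic at $x$} if it is $\sigma$-analytic in $\cO^b(V)$ for a small polydisc $V\ni x$ in a chart. Matrices and forms are treated coefficientwise.
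\end{Def}

The last notion is independent of the chart, since $s_i$ is a parameter. It is preserved by sums, products and derivatives, and by inversion when the limit is invertible. We say ``analytic'' when $\sigma$ is understood. If $\sigma$ consists of all convergent families, then analytic means convergent. So every statement about analytic families contains one about convergent families.

Call a closed subset of an $n$-dimensional complex manifold \emph{thin} if its Hausdorff measure $\cH^{2n-1}$ vanishes, and \emph{small} if $\cH^{2n-3}$ vanishes on it. By \cite{Shi}, almost every complex line through a given point of $\C^n$ meets a thin set in a set of length zero. Likewise almost every complex $2$-plane through the point meets a small set in a set of length zero.

\begin{Lem}\label{lem:cauchy}
Let $u$ be a family of holomorphic functions in a chart.
\begin{enumerate}
\item If $u$ is analytic at each point of a compact set $\bar V$, it is analytic in $C^k(\bar V)$ and in $\cO^b(V)$. If it is analytic in $L^2(V)$, it is analytic at each point of $V$.
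\item If $u$ is defined near a closed linear disc and analytic at its boundary points, it is analytic at all its points.
\item If $u$ is defined near $x$ and analytic outside a thin set, it is analytic at $x$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (1), glue the local maps $\Psi$ by a partition of unity. To return to holomorphic functions, apply the Bergman projection and restrict to a smaller set. Statement (2) is Cauchy's formula on parallel discs. For (3), apply (2) to a small disc centred at $x$ whose boundary misses the thin set.
\end{proof}

\section{Framings}\label{sec:framings}

\subsection{Chern--Simons data}

Let $E$ be a reflexive sheaf of rank $r$ on $X_s$. Its singular set $\Sigma$ has codimension at least three. We assume that $E$ carries a Hermitian metric outside $\Sigma$, with Chern connection $D$ and square integrable curvature $\Theta$.

\begin{Lem}[{cf.\ \cite{SW}}]\label{lem:closed}
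The forms $\frac{\ii}{2\pi}\tr\Theta$ and $-\frac1{8\pi^2}\tr\Theta^2$ are closed currents on $X_s$. They represent $c_1(E)$ and $\ch_2(E)$.
\end{Lem}

\begin{proof}
The forms are integrable. Their differentials are therefore flat currents of dimension at least $2n-5$ supported in $\Sigma$, and these vanish by \cite[4.1.20]{Fed}. The classes are the stated ones on $X_s\setminus\Sigma$, and $H^q(X_s,\C)\to H^q(X_s\setminus\Sigma,\C)$ is injective for $q\le4$.
\end{proof}

The Hodge numbers of the fibres are locally constant. After shrinking $S$ around $s_\infty$, we may thus fix a finite Stein cover $(\cN_a)$ of $X$ and alternating \v Cech $2$-cocycles $\kappa^1,\dots,\kappa^m$ of $\Omega^2_{X/S}$ which induce a basis of each $H^2(X_s,\Omega^2)$. For $y\in\C^m$ put $\kappa=\sum y_j\kappa^j$. A partition of unity gives smooth relative forms $\eta_{aa'}=-\eta_{a'a}$ of type $(2,0)$ and $\zeta_a$ of type $(2,1)$, linear in $y$, with
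$$\eta_{aa'}+\eta_{a'a''}-\eta_{aa''}=\kappa_{aa'a''},\qquad \zeta_{a'}-\zeta_a=\db\eta_{aa'}.$$
The forms $\db\zeta_a$ glue to a form $\hat\kappa(y)$. There is a unique $y=y(E)$ for which $\tr\Theta^2-\hat\kappa(y)$ is $\db$-exact on $X_s$. With this $y$, and with $\mathsf G$ the Green operator of $X_s$, set
\begin{equation}\label{eq:H}
H_a=\db^*\mathsf G\big(\tr\Theta^2-\hat\kappa(y)\big)+\zeta_a .
\end{equation}
Then $H_a$ is smooth outside $\Sigma$, $\db H_a=\tr\Theta^2$, and $H_{a'}-H_a=\db\eta_{aa'}$.

For a local holomorphic frame $f$ of $E$, let $\nabla_f$ be the flat connection for which $f$ is parallel. The $\mathrm{End}(E)$-valued $(1,0)$-form $A_f=D-\nabla_f$ satisfies $\db A_f=\Theta$.

\begin{Def}
A \emph{framing} of index $a$ on an open subset of $(\cN_a\cap X_s)\setminus\Sigma$ is a pair $\bff=(f,\beta)$, where $f$ is a holomorphic frame and $\beta$ is a smooth $(2,0)$-form with
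$$\db\beta=H_a-\tr(A_f\wedge\Theta).$$
We call $\bff$ a \emph{lift} of $f$. If $\bff'=(f',\beta')$ has index $a'$ and $f'=fg$, put
$$b(\bff,\bff')=\beta'-\beta-\eta_{aa'}+\tr(A_f\wedge A_{f'}).$$
The triple $(g,g^{-1},b(\bff,\bff'))$ is the \emph{transition} from $\bff$ to $\bff'$.
\end{Def}

The right-hand side of the equation for $\beta$ is $\db$-closed. So lifts exist on Stein open sets, and they are unique up to adding a holomorphic $2$-form to $\beta$. Since $\db\tr(A_f\wedge A_{f'})=\tr((A_{f'}-A_f)\wedge\Theta)$, the form $b(\bff,\bff')$ is holomorphic. It is antisymmetric in its arguments. Given $\bff$ and $a'$, any holomorphic pair $(g,b)$ with $g$ invertible determines a unique $\bff'$ of index $a'$.

We have $A_{f'}-A_f=f\,dg\,g^{-1}f^{-1}$. Hence, if also $f''=f'g'$,
\begin{equation}\label{eq:cocycle}
b(\bff,\bff'')=b(\bff,\bff')+b(\bff',\bff'')-\tr(g^{-1}dg\wedge dg'\,g'^{-1})+\kappa_{aa'a''}.
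\end{equation}
When we work inside a single $\cN_a$, we give all framings the index $a$, and the last term disappears.

\subsection{Atlases}

Let now $E_i$ be sheaves of rank $r$ on the $X_i$, with metrics as above, such that $y_i=y(E_i)$ converges. From now on $(y_i)$ belongs to every system of parameters, so the forms $\kappa_{aa'a''}$ are analytic. By \eqref{eq:cocycle}, having an analytic transition is an equivalence relation on families of framings defined near a point.

An \emph{analytic atlas} on an open set of $X_\infty$ is a collection of families of framings whose domains cover that set and whose transitions are analytic. A further family of framings is \emph{analytic in} the atlas if its transitions to the members of the atlas are analytic.

\begin{Def}
The family $(E_i)$ \emph{converges outside $Z$} if $Z\subset X_\infty$ is small and we are given an atlas $\cB$ on $X_\infty\setminus Z$ with convergent transitions.
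\end{Def}

Assume this from now on. The limits of the transition matrices define a vector bundle $E_\infty$ on $X_\infty\setminus Z$. A family of framings with convergent transitions to $\cB$ is called \emph{convergent}; its frames tend to a frame of $E_\infty$. All atlases below are understood to consist of convergent families.

The next statement is a form of Cartan's lemma on holomorphic matrices.

\begin{Lem}\label{lem:cartan}
Let $C\subset X_\infty\setminus Z$ be a product of points, circles and closed discs in a chart contained in some $\cN_a$. Let $\cA$ be an analytic atlas near $C$, and $f_\infty$ a frame of $E_\infty$ near $C$. There is a family of framings $\bff$ near $C$, analytic in $\cA$, whose frames tend to $f_\infty$. If $f_\infty$ is the limit frame of a convergent family $\bff^0$, we may arrange that the transition from $\bff^0$ to $\bff$ tends to $(1,1,0)$.
\end{Lem}

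\begin{proof}
Take a small bounded pseudoconvex neighbourhood $V$ of $C$. By H\"ormander's theorem \cite{Hor}, there are bounded operators $\mathsf K:L^2_{0,q}(V)\to L^2_{0,q-1}(V)$, $q\ge1$, with values in the domain of $\db$, such that $\db\mathsf K+\mathsf K\db=1$ on that domain.

Cover $\bar V$ by finitely many members $\bff_j$ of $\cA$. After multiplying by matrices independent of $i$, we may assume $f_j\to f_\infty$. For a partition of unity $(\chi_j)$, the sum $\phi=\sum\chi_jf_j$ is a smooth frame for almost all $i$. Write $\db\phi=\phi\theta$. Then $\theta$ is analytic in $C^1(\bar V)$, tends to $0$, and satisfies $\db\theta+\theta\wedge\theta=0$.

The equation $\psi=1-\mathsf K(\theta\psi)$ has a unique solution in $L^2(V)$. It is analytic and tends to $1$. The form $\delta=\db\psi+\theta\psi$ satisfies
$$\delta=\mathsf K\db(\theta\psi)=-\mathsf K(\theta\wedge\delta),$$
so $\delta=0$. Thus $f=\phi\psi$ is holomorphic. By Lemma \ref{lem:cauchy}(1), the matrices $f_j^{-1}f$ are analytic and tend to $1$. In particular $f$ is a frame near $C$.

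Lift $f$ locally by requiring that the $b$-component of the transition from $\bff_j$ be zero. By \eqref{eq:cocycle}, the differences of these lifts form an analytic cocycle of holomorphic $2$-forms. A partition of unity and the operator $\mathsf K$ of a smaller neighbourhood write it as the coboundary of an analytic cochain. This gives $\bff$. For the last assertion, subtract the fixed form $\lim b(\bff^0,\bff)$ from the lift.
\end{proof}

\section{Jumping discs and denominators}\label{sec:discs}

\subsection{A residue formula}

Let $\Delta$ be the unit disc. On $\bar\Delta^n$ we use coordinates $(t,z)$, with $t=(t',w)$ and $t'\in\bar\Delta^{n-2}$. Put
$$\ell_t=\{t\}\times\bar\Delta,\qquad R_1=\bar\Delta^{n-1}\times\partial\Delta,\qquad R_2=\bar\Delta^{n-2}\times\partial\Delta\times\bar\Delta .$$
In this subsection $E$ is a single sheaf, $\bar\Delta^n$ is a coordinate polydisc in $\cN_a\cap X_s$, and $\bfe$ is a framing near $R_1$, with frame $e$.

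We call $\ell_t$ \emph{regular} if $E$ is locally free near $\ell_t$ and has a frame $v$ along $\ell_t$ such that $g=e^{-1}v$ extends to an invertible holomorphic matrix on $1\le|z|\le\infty$ with $g(\infty)=1$. Let $f$ be any frame near $\ell_t$ and write
$$e=f\gamma,\qquad v=fh .$$
Then regularity means that $\gamma^{-1}$ has a Birkhoff factorization $gh^{-1}$.

Let $\Pi$ be the projection of $L^2(\partial\Delta)^r$ onto the Hardy space $L^2_+$, and let $\mathsf T=\Pi\gamma^{-1}$, acting on $L_+^2$. This Toeplitz operator is Fredholm. It is invertible exactly when the factorization exists \cite{CG}, and then
\begin{equation}\label{eq:toeplitz}
\mathsf T^{-1}=h\,\Pi\,g^{-1},\qquad h=\mathsf T^{-1}(1).
\end{equation}
So regularity is an open condition, and $v$ is unique and holomorphic in $t$. Over the regular discs, $v$ has a unique lift $\bfv$ such that the coefficients of $b(\bfe,\bfv)$ contain only negative powers of $z$. It is obtained from any lift $\bfv_0$ by subtracting $[b(\bfe,\bfv_0)]_+$, where $[\ ]_+$ denotes the non-negative part of the Laurent series in $z$. We call $\bfv$ the \emph{Birkhoff framing}.

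\begin{Lem}\label{lem:residue}
Suppose that all discs in $R_2$ are regular, and put
$$\nu_j(t')=\frac1{2(2\pi\ii)^2}\oint_{|w|=1}\oint_{|z|=1}w^j\,b(\bfe,\bfv)(\partial_w,\partial_z)\,dz\,dw .$$
Then $\nu_0$ is a constant integer $k\ge0$. Let $P(t',w)$ be the monic polynomial of degree $k$ in $w$ whose roots have power sums $\nu_1,\dots,\nu_k$, and let $Q=P^{r+1}$.
\begin{enumerate}
\item If $t\in\Delta^{n-1}$ and $P(t)\ne0$, then $\ell_t$ is regular. If for one $t'$ all the discs $\ell_{(t',w)}$ are regular, then $P=1$.
\item Let $\bff$ be a framing on an open subset of $\Delta^n\setminus\Sigma$ and write $v=fh$. Then $Qh$, $Qh^{-1}$, $Q\,dh\,h^{-1}$ and $Q\,b(\bff,\bfv)$ are holomorphic.
\end{enumerate}
\end{Lem}

\begin{proof}
Since $\Sigma$ misses $R_1\cup R_2$, its projection $\Xi\subset\Delta^{n-2}$ is a nowhere dense analytic set. Fix $t'\notin\Xi$ and a framing $\bff$ near $\{t'\}\times\bar\Delta^2$. Put $A=d\gamma\,\gamma^{-1}$ and $B=dh\,h^{-1}$, and denote their components by $A_w$, $A_z$, $B_w$, $B_z$. By \eqref{eq:cocycle},
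\begin{equation}\label{eq:three}
b(\bfe,\bfv)=b(\bfe,\bff)+b(\bff,\bfv)+\tr(A\wedge B).
\end{equation}
The first term on the right is holomorphic for $|w|\le1$ and the second for $|z|\le1$. So only the third contributes to $\nu_j$.

The operator $\mathsf T(w)$ is holomorphic in $w$ and invertible for $|w|=1$. It is therefore invertible outside a finite set of points $w_l\in\Delta$. We have $\partial_w\mathsf T=-\Pi\gamma^{-1}A_w$ and $\Pi g^{-1}\Pi=\Pi g^{-1}$. Hence \eqref{eq:toeplitz} gives, on $L^2_+$,
\begin{equation}\label{eq:operator}
\mathsf T^{-1}\partial_w\mathsf T+\Pi A_w=(\Pi-h\Pi h^{-1})A_w .
\end{equation}
The operator $\Pi-h\Pi h^{-1}$ takes values in $L^2_+$ and has the smooth kernel
$$\frac{1-h(z)h(\zeta)^{-1}}{\zeta-z}\,\frac{d\zeta}{2\pi\ii}.$$
So \eqref{eq:operator} is of trace class, with trace
$$\Lambda(w)=\frac1{2\pi\ii}\oint\tr(A_wB_z)\,dz .$$

Near $w_l$, a Schur complement gives $\mathsf T=U_1(M\oplus1)U_2$, with invertible holomorphic operators $U_1,U_2$ and a finite holomorphic square matrix $M$. Let $k_l\ge1$ be the order of $\det M$ at $w_l$. Then $(w-w_l)^{k_l}\mathsf T^{-1}$ is holomorphic there. For any bounded operator $N$, the difference $(M\oplus1)^{-1}N(M\oplus1)-N$ has finite rank and trace zero. It follows that \eqref{eq:operator} is the sum of an operator holomorphic at $w_l$ and an operator of finite rank with trace $\partial_w\log\det M$. The first summand is holomorphic in the trace norm on a punctured disc, hence also at $w_l$ by Cauchy's formula. Thus $\Lambda$ has a simple pole at $w_l$, with residue $k_l$.

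From $h=\gamma g$ we get $B-A=\gamma\,dg\,g^{-1}\gamma^{-1}$. So $\tr((B_w-A_w)(B_z-A_z))$ is holomorphic for $|z|\ge1$ and is $O(z^{-3})$ at infinity. Its integral over $|z|=1$ vanishes, and so does that of $\tr(B_wB_z)$. Therefore
$$\frac1{2\pi\ii}\oint\tr(A_wB_z-A_zB_w)\,dz=2\Lambda(w)-\frac1{2\pi\ii}\oint\tr(A_wA_z)\,dz .$$
The last integral is holomorphic for $|w|\le1$. We obtain
$$\nu_j(t')=\sum_lk_lw_l^j .$$
By continuity $\nu_0$ is a constant integer $k\ge 0$, and $P=\prod(w-w_l)^{k_l}$ for $t'\notin\Xi$. This proves the second assertion of (1).

It follows that $Ph$ is holomorphic in $w$, and jointly in all variables by Cauchy's formula on $|w|=1$. The function $\det\gamma$ has winding number zero in $z$, and $\det h=\exp[\log\det\gamma]_+$. So $\det h$ is holomorphic and has no zeros. Consequently $P^{r-1}h^{-1}$ and $QB$ are holomorphic.

Thus $Pv$, and $P^{r-1}$ times the dual frame, are tuples of holomorphic sections of $E$ and $E^*$ near $R_2$ and over $\Delta^{n-2}\setminus\Xi$. On a polydisc a reflexive sheaf is the kernel of a holomorphic matrix. So Cauchy's formula in $w$ extends these sections across $\Xi\times\Delta^2$. Hence $v$ extends to a frame on $\{P\ne0\}$. The conditions on the Laurent series of $g^{\pm1}$ persist by continuity. This proves (1), and (2) except for its last item.

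Finally, \eqref{eq:three} gives $b(\bff,\bfv)=-[b(\bfe,\bff)+\tr(A\wedge B)]_+$, so $Q\,b(\bff,\bfv)$ is holomorphic for our chosen $\bff$. By \eqref{eq:cocycle} the same holds for every framing over $\Delta^{n-2}\setminus\Xi$. The remaining set $\{P=0\}\cap(\Xi\times\Delta^2)$ has codimension at least two.
\end{proof}

\begin{Cor}\label{cor:denominators}
Let $\bfv,\bfv'$ be Birkhoff framings on two such polydiscs in $X_s$, with polynomials $Q,Q'$. The transition from $\bfv$ to $\bfv'$, multiplied by $QQ'$, is holomorphic on the intersection of the open polydiscs.
\end{Cor}

\begin{proof}
Outside $\Sigma$, insert a local framing and use \eqref{eq:cocycle} and Lemma \ref{lem:residue}(2). Then extend across $\Sigma$.
\end{proof}

\subsection{Adapted polydiscs}

We return to a family $(E_i)$ converging outside $Z$. An \emph{adapted polydisc} consists of a polydisc $\bar U\cong\bar\Delta^n$ in a chart contained in some $\cN_a$, with $R_1\cup R_2$ disjoint from $Z$, and a frame $e_\infty$ of $E_\infty$ near $R_1$ for which all discs in $R_2$ are regular. We denote by $U^\circ$ the open part of $U$ swept out by the discs $\ell_t$ that miss $Z$ and are regular for $e_\infty$.

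\begin{Lem}\label{lem:adapted}
Let $Y\supset Z$ be small and $x\in X_\infty$. For almost every linear coordinate system centred at $x$ in a given chart, there are arbitrarily small adapted polydiscs centred at $x$ with $R_1\cup R_2$ disjoint from $Y$. In any adapted polydisc, $U\setminus U^\circ$ is thin, and so is the union of the discs $\ell_t$ meeting $Y$.
\end{Lem}

\begin{proof}
For almost all coordinates, $Y\cap\{t'=0\}$ has length zero. Choose a small $\rho$ such that the circle $\{t=0,\ |z|=\rho\}$ misses $Y$. Then $\{|t|\le\varepsilon,\ |z|=\rho\}$ misses $Y$ for small $\varepsilon$, and $E_\infty$ has a frame $e_\infty$ near this set by the Oka--Grauert principle.

There is an annulus in $|w|<\varepsilon$, centred at $0$, over which the discs $\{t=(0,w),\ |z|\le\rho\}$ miss $Y$. Multiplying $e_\infty$ by a matrix depending only on $z$, we make it extend to a frame on one of these discs. That disc is then regular, so the non-regular values of $w$ are discrete in the annulus. Choose a circle avoiding them, restrict $t'$ to a small polydisc, and rescale.

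For the last assertions, the projection of $Y\cap\bar U$ to $\bar\Delta^{n-1}$ is closed and $\cH^{2n-3}$-null. So its preimage is thin. For $Y=Z$, the complement of this projection in $\Delta^{n-1}$ is connected. There the non-regular discs form a proper analytic subset, since $\mathsf T$ is a holomorphic family of Fredholm operators which is invertible near $|w|=1$.
\end{proof}

\begin{Lem}\label{lem:birkhoff}
Let $U$ be adapted. Let $\bfe$ be a family of framings near $R_1$ with limit frame $e_\infty$, analytic in an analytic atlas $\cA$.
\begin{enumerate}
\item If $\ell_t$ lies in the domain of $\cA$ and is regular for $e_\infty$, then the Birkhoff framings $\bfv$ are defined near $\ell_t$ and are analytic in $\cA$ there.
\item If $\cA$ is defined near $R_1\cup R_2$, the polynomials $P$ are analytic. Their limit $P_\infty$ depends only on the adapted polydisc and on $\cB$.
\end{enumerate}
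\end{Lem}

\begin{proof}
(1) Lemma \ref{lem:cartan} gives an analytic family $\bff$ near $\ell_t$. The operators $\mathsf T$ form an analytic family, uniformly for nearby $t$, with invertible limit. By \eqref{eq:toeplitz}, $h$ is analytic on the open disc. It is analytic on the closed disc because the radius of the circle may be slightly increased. Choose $\bfv_0$ with $b(\bff,\bfv_0)=0$. Then $[b(\bfe,\bfv_0)]_+$ is analytic, and hence so is $\bfv$.

(2) By (1) the $\nu_j$ are analytic. The integer $\nu_0$ converges, so it is constant for almost all $i$. Newton's identities show that $P$ is analytic. For another choice $\bfe'$ we have $e^{-1}e'\to1$ near $R_1$ and $v^{-1}v'\to1$ near $R_2$. By \eqref{eq:cocycle}, the limits of $b(\bfe,\bfv)$ and $b(\bfe',\bfv')$ differ by the sum of a form holomorphic near $R_1$ and one holomorphic near $R_2$. These do not contribute to the $\nu_j$.
\end{proof}

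\section{Reduction to finitely many parameters}\label{sec:finite}

We keep a family $(E_i)$ converging outside $Z$ and begin with some choices, which depend only on the limit.

Given $x\in X_\infty$, take an adapted polydisc centred at $x$, with limit polynomial $P_\infty$. Take a second one, with limit polynomial $P'_\infty$, such that $P_\infty$ does not vanish identically on its central disc $\ell_0$. Near $x$, every component of $\{P_\infty=0\}$ is then finite over the $t$-space of the second polydisc. As $P'_\infty$ is a non-zero function on that space, $\{P_\infty=P'_\infty=0\}$ has codimension at least two near $x$.

By compactness we obtain finitely many adapted polydiscs $U_\alpha$ and open sets $N_\alpha\Subset U_\alpha$ covering $X_\infty$, with the following property. Each $\alpha$ has a partner $\bar\alpha$ such that $N_{\bar\alpha}=N_\alpha$ and
\begin{equation}\label{eq:coprime}
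\operatorname{codim}\{P_{\alpha,\infty}=P_{\bar\alpha,\infty}=0\}\ge2\quad\text{near }\bar N_\alpha .
\end{equation}

Every point of $\bar N_\alpha\cap\bar N_{\alpha'}$ is the centre of a closed disc in $U_\alpha\cap U_{\alpha'}$ whose boundary lies in $U^\circ_\alpha\cap U^\circ_{\alpha'}$, because the complement of this set is thin. The same holds for small translates of the disc. So there is a compact set $C_{\alpha\alpha'}\subset U^\circ_\alpha\cap U^\circ_{\alpha'}$ such that $\bar N_\alpha\cap\bar N_{\alpha'}$ is covered by discs in $U_\alpha\cap U_{\alpha'}$ with boundary in $C_{\alpha\alpha'}$.

Let $K$ be the union of the sets $R_1\cup R_2$ of all the $U_\alpha$, together with the discs $\ell_t$ of $U_\alpha$ and of $U_{\alpha'}$ that meet $C_{\alpha\alpha'}$, for all $\alpha,\alpha'$. This is a compact subset of $X_\infty\setminus Z$.

\begin{Prop}\label{prop:extension}
Let $\cA$ be a $\sigma$-analytic atlas near $K$. Choose framings $\bfe_\alpha$ by Lemma \ref{lem:cartan}, and let $\bfv_\alpha$ and $Q_\alpha$ be the resulting Birkhoff framings and polynomials.
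\begin{enumerate}
\item The $Q_\alpha$ are $\sigma$-analytic. The transition from $\bfv_\alpha$ to $\bfv_{\alpha'}$, multiplied by $Q_\alpha Q_{\alpha'}$, is $\sigma$-analytic at every point of $\bar N_\alpha\cap\bar N_{\alpha'}$.
\item There is a $\sigma$-analytic atlas $\cA'$ on all of $X_\infty\setminus Z$ with the following property. If $\sigma'\supset\sigma$ and $\cA\cup\cB$ is a $\sigma'$-analytic atlas, then so is $\cA'\cup\cB$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) By Lemma \ref{lem:birkhoff}, $Q_\alpha$ is analytic, and $\bfv_\alpha,\bfv_{\alpha'}$ are analytic in $\cA$ along $C_{\alpha\alpha'}$. The product in question is holomorphic on $U_\alpha\cap U_{\alpha'}$ by Corollary \ref{cor:denominators}. Now apply Lemma \ref{lem:cauchy}(2).

(2) By Lemma \ref{lem:residue}(1), $\bfv_\alpha$ is defined near each point of $U_\alpha$ where $P_{\alpha,\infty}\ne0$. Let $\sigma'$ be as in the statement. Lemma \ref{lem:birkhoff}(1), applied to $\cB$, shows that $\bfv_\alpha$ is $\sigma'$-analytic in $\cB$ on $U_\alpha^\circ$. By Lemma \ref{lem:cauchy}(3) this remains true on $U_\alpha\setminus(Z\cup\{P_{\alpha,\infty}=0\})$. Taking for $\sigma'$ all convergent families, we see that $\bfv_\alpha$ is convergent there.

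By (1), the $\bfv_\alpha$ on the sets $N_\alpha\setminus(Z\cup\{P_{\alpha,\infty}=0\})$ form a $\sigma$-analytic atlas $\cA_1$. Its domain is the complement of a closed set $Y\supset Z$, which is small by \eqref{eq:coprime}.

Let $x\in Y\setminus Z$. Lemma \ref{lem:adapted} gives a closed polydisc centred at $x$ and disjoint from $Z$, whose set $R_1\cup R_2$ misses $Y$. We take for $e_\infty$ the restriction of a frame on the whole closed polydisc, so that every disc is regular. Choose $\bfe$ analytic in $\cA_1$, by Lemma \ref{lem:cartan}.

By Lemma \ref{lem:birkhoff}(1), applied to $\cB$, the Birkhoff framings are defined on the whole polydisc. They are $\sigma'$-analytic in $\cB$, and in particular convergent. By the same lemma applied to $\cA_1$, they are $\sigma$-analytic in $\cA_1$ outside a thin set. Let $\cA'$ consist of $\cA_1$ and these framings, for all $x\in Y\setminus Z$. Its transitions are holomorphic, and are $\sigma$-analytic outside thin sets. They are therefore $\sigma$-analytic everywhere.
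\end{proof}

\begin{Th}\label{thm:finite}
If $(E_i)$ converges outside a small set, there is a member $J$ of the filter such that $\{E_i\mid i\in J\}$ is bounded.
\end{Th}

\begin{proof}
\textbf{Step 1. Coordinates.} Choose finitely many polydiscs $V_j^-\Subset V_j\Subset V_j^+$ in charts, such that the $V_j^-$ cover $K$ and a member $\bff^0_j$ of $\cB$ is defined near $\overline{V_j^+}$.

Let $\mathbb G$ be the Banach space of tuples $u=(u_j)$, where $u_j$ consists of a bounded holomorphic matrix $u_j^1$ and a bounded holomorphic $2$-form $u_j^2$ on $V_j$. Define $\mathbb G^+$ in the same way with $V_j^+$. The restriction $\mathbb G^+\to\mathbb G$ is injective and compact. For small $u$, let $\bff_j\cdot u_j$ be the framing of the same index as $\bff_j$ whose transition from $\bff_j$ has $g=1+u_j^1$ and $b=u_j^2$. By \eqref{eq:cocycle},
$$(\bff\cdot u)\cdot u'=\bff\cdot(u*u'),$$
where $*:\mathbb G^+\times\mathbb G^+\to\mathbb G$ is holomorphic near $0$ and its differential at $0$ is addition.

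Choose open sets $V_{jl}\Subset V'_{jl}\Subset V_j\cap V_l$ in the chart of $V_j$, with $V_{jl}\supset\overline{V_j^-}\cap\overline{V_l^-}$. Let $\mathbb B$ and $\mathbb B'$ be the Banach spaces of tuples, each entry made of two matrices and a $2$-form, bounded and holomorphic on $V_{jl}$ and $V'_{jl}$ respectively. The restriction $\mathbb B'\to\mathbb B$ is compact.

\textbf{Step 2. Choice of gauge.} Replace $I$ temporarily by $I\times\mathbb G$, with the product of the given filter and the neighbourhood filter of $0$. Put $E_{(i,u)}=E_i$. This does not change the limit or the set $K$.

Let $\bff_j=\bff^0_j\cdot u_j$, and let $\tau\in\mathbb B$ be the tuple of transitions of these framings. For $\sigma=(s,y,\tau)$, the $\bff_j$ on the sets $V_j^-$ form a $\sigma$-analytic atlas $\cA$ near $K$. Let $\cA'$ be given by Proposition \ref{prop:extension}. Lemma \ref{lem:cartan} yields framings $\bff'_j$ near $\overline{V_j^+}$ which are $\sigma$-analytic in $\cA'$ and whose transitions from $\bff_j^0$ tend to $(1,1,0)$.

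Let $\sigma'$ consist of $\tau$, $u$ and all convergent families that depend on $i$ alone. Then $\cA\cup\cB$ is $\sigma'$-analytic, and $\tau$ is analytic in the other members of $\sigma'$. By Proposition \ref{prop:extension}(2),
$$\bff'=\bff^0\cdot\Gamma(u,\lambda_i)$$
for almost all $(i,u)$. Here $\lambda_i\to\lambda_\infty$ is a convergent family in some Banach space, and $\Gamma$ is a holomorphic germ with values in $\mathbb G^+$ and $\Gamma(0,\lambda_\infty)=0$.

The operator $\mathsf L=\partial_u\Gamma(0,\lambda_\infty)$ is compact as an endomorphism of $\mathbb G$, so $1-\mathsf L$ is Fredholm. Every $u$ is congruent to $\mathsf Lu\in\mathbb G^+$ modulo the image of $1-\mathsf L$. Hence $\mathbb G=(1-\mathsf L)\mathbb G+\mathbb G_0$ for a finite dimensional subspace $\mathbb G_0\subset\mathbb G^+$. The map
$$(u,\xi)\mapsto u-\Gamma(u,\lambda_\infty)*\xi,\qquad \mathbb G\times\mathbb G_0\to\mathbb G,$$
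has surjective differential at $0$, with finite dimensional kernel. The implicit function theorem gives $u_i\to0$ in $\mathbb G$ and $\xi_i\to0$ in $\mathbb G_0$ such that
$$u_i=\Gamma(u_i,\lambda_i)*\xi_i\quad\text{for almost all }i .$$
We now substitute $u=u_i$ and return to the index set $I$. All the relations above hold for almost all $i$, and in addition $\bff_j=\bff'_j\cdot\xi_j$ on $V_j$.

\textbf{Step 3. A Fredholm equation.} The transitions of the $\bff'_j$ are $(s,y,\tau)$-analytic. So those of the $\bff_j$ are $(s,y,\xi,\tau)$-analytic on all of $V_j\cap V_l$, and thus in $\mathbb B'$. Restricting to $\mathbb B$, we obtain
$$\tau_i=\Phi(s_i,y_i,\xi_i,\tau_i)$$
for a holomorphic germ $\Phi$ with $\partial_\tau\Phi$ compact. Let $\pi$ be a projection of $\mathbb B$ onto the finite dimensional kernel of $1-\partial_\tau\Phi$ at the limit point. The map
$$(s,y,\xi,\tau)\mapsto(s,y,\xi,\pi\tau,\tau-\Phi)$$
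has split injective differential, hence a local holomorphic left inverse. Therefore $\tau_i$ is a holomorphic function of the finite dimensional parameter
$$q_i=(s_i,y_i,\xi_i,\pi\tau_i).$$
So $\cA$ is a $q$-analytic atlas near $K$. By Proposition \ref{prop:extension}(1), the functions $Q_\alpha$ and the matrices $Q_\alpha Q_{\alpha'}v_\alpha^{-1}v_{\alpha'}$ are $q$-analytic on $\bar N_\alpha$ and $\bar N_\alpha\cap\bar N_{\alpha'}$ respectively.

\textbf{Step 4. The family of sheaves.} Let $T$ be the smallest germ of a reduced analytic set at $q_\infty=\lim q_i$ that contains almost all $q_i$. It exists because the local ring is noetherian, and it is a germ over $S$. Suppose a holomorphic germ on $X_T$ at a point of $X_\infty$ vanishes on the fibres over almost all $q_i$. Then it is zero, since its Taylor coefficients along the fibres vanish on $T$.

The local analytic expressions from Step 3 therefore patch together. After shrinking $T$, we get open neighbourhoods $\tilde N_\alpha=\tilde N_{\bar\alpha}$ of $\bar N_\alpha$ covering $X_T$, holomorphic functions $\cQ_\alpha$ on them, and holomorphic matrices $\cG_{\alpha\alpha'}$ on their intersections. Over almost all $q_i$ these restrict to $Q_\alpha$ and $Q_\alpha Q_{\alpha'}v_\alpha^{-1}v_{\alpha'}$. For the same reason the matrices $\cG_{\alpha\alpha'}/(\cQ_\alpha\cQ_{\alpha'})$ satisfy the cocycle relations. They define a vector bundle $\cE^\circ$ on the union of the sets $\tilde N_\alpha\setminus\{\cQ_\alpha=0\}$.

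By \eqref{eq:coprime} we may assume that $W_\alpha=\{\cQ_\alpha=\cQ_{\bar\alpha}=0\}$ has codimension at least two in every fibre. On $\tilde N_\alpha$ consider the coherent sheaf
$$\cE_\alpha=\{(\phi,\phi')\in\cO^r\oplus\cO^r\mid \cQ_{\bar\alpha}^2\,\phi=\cG_{\alpha\bar\alpha}\,\phi'\}.$$
Regard $\phi/\cQ_\alpha$ and $\phi'/\cQ_{\bar\alpha}$ as the coordinates of one section in the trivializations $\alpha$ and $\bar\alpha$. This identifies $\cE_\alpha$ with $\cE^\circ$ outside $W_\alpha$. Indeed, where $\cQ_{\bar\alpha}\ne0$ the vector $\phi'$ is arbitrary and determines $\phi$. Where $\cQ_\alpha\ne0$ the vector $\phi$ is arbitrary and $\phi'=\cG_{\bar\alpha\alpha}\phi/\cQ_\alpha^2$.

Holomorphic functions on $X_T$ extend uniquely across analytic sets of fibrewise codimension at least two. So do sections of the kernels $\cE_\alpha$. Hence the $\cE_\alpha$ glue to a coherent sheaf $\cE$ on $X_T$.

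For almost all $i$, the sheaves $\cE_{q_i}$ and $E_i$ are isomorphic outside a closed set that is locally contained in an analytic set of codimension two. Thus $E_i\cong(\cE_{q_i})^{**}$. Since duals of bounded sets are bounded, the theorem follows.
\end{proof}

\section{Bounded sets of coherent sheaves}\label{sec:bounded}

Our main result is the following criterion.

\begin{Th}\label{thm:main}
Let $X\to S$ be a proper holomorphic submersion of complex manifolds with connected fibres of dimension $n\ge2$, endowed with a smooth family of K\"ahler forms on the fibres. A set $\gF$ of isomorphism classes of torsion-free sheaves on the fibres is bounded if and only if both of the following hold:
\begin{enumerate}
\item the rank and $\mu_{\max}$ are locally bounded above on $\gF$;
\item $\deg_0,\dots,\deg_{n-1}$ are locally bounded below on $\gF$.
\end{enumerate}
\end{Th}

The conditions are necessary. On a bounded set the degrees, and hence the ranks, are locally bounded. Apply Theorem \ref{thm:toma}(3) to the quotients $F/F'$ with $F\in\gF$ and $\deg_{n-1}F'\ge0$. This bounds $\deg_{n-1}F'$ above, and hence bounds $\mu_{\max}$.

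Up to reflexive hulls, two of the degrees suffice.

\begin{Th}\label{thm:reflexive}
In the same setting, suppose that $\gF$ satisfies condition (1), and that $\deg_{n-1}$ and $\deg_{n-2}$ are locally bounded below on $\gF$. Then $\{F^{**}\mid F\in\gF\}$ is bounded.
\end{Th}

Both theorems rest on the stable reflexive case. For the rest of this section we work over a fixed compact set $L\subset S$.

\begin{Lem}[Key Lemma]\label{lem:key}
On a set of stable reflexive sheaves over $L$ with bounded rank and bounded slope, $\deg_{n-2}$ is bounded above. If it is also bounded below, the set is bounded.
\end{Lem}

By Bando and Siu \cite[Theorem 3]{BS}, a stable reflexive sheaf $E$ has a Hermitian metric outside $\Sigma$ with square integrable curvature $\Theta$, such that $\ii\Lambda_\omega\Theta$ is a constant multiple of the identity. The constant is determined by $\mu(E)$ and the volume. We always use this metric.

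We need the $\varepsilon$-regularity theorem for it. For smooth connections this is due to Uhlenbeck and Nakajima \cite{Nak}, \cite[Theorem 2.2.1]{Tia}: on a small ball $B(x,\rho)$ on which $\rho^{4-2n}\int|\Theta|^2$ is small, $\rho^2|\Theta|$ is bounded on the half ball by a constant times the square root of that quantity. The derivatives of $\Theta$ are then controlled in the interior. The version with singularities is also known, cf.\ \cite{Tia,TT}. We include a proof in the form needed here.

\begin{Lem}\label{lem:epsilon}
Given $L$ and bounds on the rank and slope, there are $\varepsilon,\rho_0,C_k>0$ with the following property. If $E$ is stable and reflexive, $\rho\le\rho_0$ and
$$\rho^{4-2n}\int_{B(x,\rho)}|\Theta|^2<\varepsilon,$$
then $E$ is locally free on $B(x,\rho/2)$, and $|D^k\Theta|\le C_k\rho^{-2-k}$ on $B(x,\rho/8)$.
\end{Lem}

\begin{proof}
We first prove monotonicity. At a point $x'$ choose unitary coordinates and a potential $\varphi=|\cdot|^2+O(|\cdot|^3)$ with $\omega=\ii\partial\db\varphi$. The primitive part $\Theta^0$ of $\Theta$ differs from $\Theta$ by a bounded constant multiple of $\omega\cdot\mathrm{id}$. So $\Upsilon=\tr(\Theta^0)^2$ is a closed current by Lemma \ref{lem:closed}, and $\Upsilon\wedge\omega^{n-2}$ is a positive multiple of $|\Theta^0|^2\omega^n$. Put $m(\delta)=\delta^{2-n}\int_{\varphi<\delta}\Upsilon\wedge\omega^{n-2}$. Stokes' theorem gives the Lelong--Jensen formula
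$$m(\delta_2)-m(\delta_1)=\int_{\delta_1<\varphi<\delta_2}\Upsilon\wedge(\ii\partial\db\log\varphi)^{n-2}.$$
In a unitary frame whose first vector points along the gradient of $\varphi$, we have $\varphi\,\ii\partial\db\log\varphi=\omega'+O(\sqrt\varphi)$, where $\omega'$ is diagonal with entries $0,1,\dots,1$. The form $\Upsilon\wedge\omega'^{\,n-2}$ is a positive multiple of
$$\sum_{k\ge2}\big(|\Theta^0_{1\bar k}|^2-\langle\Theta^0_{1\bar1},\Theta^0_{k\bar k}\rangle\big)=\sum_{k\ge1}|\Theta^0_{1\bar k}|^2\ge0 .$$
Thus $m'\ge-C\delta^{5/2-n}(\delta^{n-2}m)'$, and $e^{C'\sqrt\delta}m(\delta)$ is non-decreasing for small $\delta$. So the normalized energy of every ball of radius at most $\rho/2$ centred in $B(x,\rho/2)$ is at most $C(\varepsilon+\rho_0^4)$.

By the smooth theorem, it remains to exclude singular points in $B(x,\rho/2)$. Suppose they occur for a sequence of sheaves $E_j$ with $\varepsilon,\rho_0\to0$. For each $j$, pick a smooth point of the singular set in that ball, straighten the singular set, and rescale by a sufficiently large factor. Passing to a subsequence, we get sheaves on the polydisc of radius $2$, with K\"ahler metrics tending to the Euclidean one. Their singular set is the linear space $\Sigma$ on which the last $c\ge3$ coordinates vanish. Their curvatures tend to zero, with all derivatives, locally outside $\Sigma$.

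By Uhlenbeck's gauge theorem \cite{Uhl}, a subsequence converges outside $\Sigma$ to a flat bundle. This bundle is trivial, since the complement of $\Sigma$ is simply connected. Let $e_\infty$ be a global frame. As $c\ge3$, both $R_1\cup R_2$ and some slice $\{t'\}\times\bar\Delta^2$ miss $\Sigma$. The assertions about frames in Lemmas \ref{lem:cartan} and \ref{lem:birkhoff}(1) are local and their proofs do not involve lifts. They give frames $e_j$ near $R_1$ for which, when $j$ is large, all discs in $R_2$ and in that slice are regular. Lift $e_j$ to a framing. Lemma \ref{lem:residue}(1) gives $P=1$, so $E_j$ is free on $\Delta^n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
The form $\tr\Theta^2\wedge\omega^{n-2}$ is a positive multiple of $(|\Theta|^2-|\Lambda_\omega\Theta|^2)\omega^n$. The other terms in $\deg_{n-2}E$ are $O(1+\|\Theta\|_{L^1})$. So Lemma \ref{lem:closed} gives
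$$\deg_{n-2}E\le C-c\,\|\Theta\|^2_{L^2},$$
with uniform constants $C,c>0$. This proves the first assertion, and it bounds $\|\Theta\|_{L^2}$ under the hypothesis of the second.

Suppose that the set in question, which we write as $\{E_i\}_{i\in I}$, is not bounded. A finite union of bounded sets is bounded. So there is an ultrafilter on $I$ that contains no bounded subset. Along it the rank is constant, $s_i\to s_\infty$, and the energy measures $|\Theta_i|^2\omega_{s_i}^n$ converge weakly to a finite measure $\mathfrak m$ on $X_\infty$. Let
$$Z=\{x\in X_\infty\mid \mathfrak m(\bar B(x,\rho))\ge\varepsilon'\rho^{2n-4}\text{ for all }0<\rho\le\rho_0\},$$
where $\varepsilon'$ is a sufficiently small multiple of $\varepsilon$. This set is closed, and $\cH^{2n-4}(Z)<\infty$ by the Vitali covering lemma. Hence $Z$ is small.

Near each point outside $Z$, Lemma \ref{lem:epsilon} applies on a fixed ball for almost all $i$. There Uhlenbeck's theorem gives unitary frames in which the connection forms are bounded in every $C^k$. On a sufficiently small fixed ball, the equation for $\psi$ in the proof of Lemma \ref{lem:cartan} turns them into holomorphic frames $f_i$. By elliptic regularity, the matrices of the metrics in these frames and their inverses are bounded in every $C^k$ on a smaller ball.

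The currents $\tr\Theta_i^2$ have bounded mass, so the $y_i$ are bounded and converge. The Green operators of the fibres are uniformly bounded on Sobolev spaces, because the Hodge numbers are constant. Thus $\mathsf G(\tr\Theta_i^2-\hat\kappa(y_i))$ is bounded in a Sobolev space of negative order. Its Laplacian is locally bounded in every $C^k$ outside $Z$. By interior estimates, so are the forms $H_a$ of \eqref{eq:H}.

Solving for $\beta$ on small balls, we obtain lifts of the $f_i$ with locally bounded transitions. By Montel's theorem these transitions converge along the ultrafilter. So $(E_i)$ converges outside $Z$, and Theorem \ref{thm:finite} contradicts the choice of the ultrafilter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (1) and (2), and let $F\in\gF_L$. Refine the Harder--Narasimhan filtration of $F$ to one with torsion-free stable quotients $F_1,\dots,F_l$. Their slopes are at most $\mu_{\max}(F)$, and $\sum\rk(F_j)\mu(F_j)$ is bounded below. So all these slopes are bounded. We have
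$$\deg_{n-2}F\le\sum_j\deg_{n-2}F_j^{**}.$$
Each summand is bounded above by the Key Lemma, hence each is also bounded below. By the Key Lemma again, the $F_j^{**}$ form a bounded set.

The sheaves $\cT=\bigoplus F_j^{**}/F_j$ are therefore dominated. Their degrees
$$\deg_k\cT=\sum_j\deg_kF_j^{**}-\deg_kF$$
are bounded above, so they form a bounded set by Theorem \ref{thm:toma}(2). By Theorem \ref{thm:toma}(1), so do the kernels $\bigoplus F_j$, their direct summands $F_j$, and finally the iterated extensions $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reflexive}]
Passing to $F^{**}$ preserves the hypotheses, so we may assume $F$ reflexive. We argue by induction on the bound for the rank. Let $F_1\subset F$ be a saturated stable subsheaf of maximal slope. It is reflexive. As in the preceding proof, the sheaves $F_1$ form a bounded set. We may assume $F_2=F/F_1\ne0$. The sheaves $F_2$ satisfy the hypotheses of the theorem and have smaller rank, so the $F_2^{**}$ form a bounded set.

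Put $\cT=F_2^{**}/F_2$. We shall annihilate $\cT$ by an ideal from a bounded set. The $(n-2)$-cycle of $\cT$ has bounded volume. By Bishop's theorem it lies in a compact part of the relative cycle space \cite{BM}, and its multiplicities are at most some fixed $k$. Let $\cJ$ be the ideal of the corresponding fibre of the graph of the universal cycle. These ideals form a bounded set, and $\cJ^k\cT$ is supported in codimension at least three.

Let $\cJ_1$ be the Fitting ideal of $F_1$ of index $\rk F_1$, which defines its singular set. Fitting ideals commute with base change, so these ideals also form a bounded set. Locally $\cJ_1$ is generated by the minors $\phi$ of a presentation matrix $M$ whose size is the generic rank of $M$. By Cramer's rule, each non-zero such $\phi$ satisfies $MM'M=\phi M$ for some matrix $M'$. The matrix $\phi-MM'$ then shows that multiplication by $\phi$ on $F_1$ factors through a free module.

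Consider a section of $F_2^{**}$ on a small ball $V$ which lies in $F_2$ outside an analytic set $Y$ of codimension at least three. The obstruction to lifting it to $F$ on $V\setminus Y$ lies in $H^1(V\setminus Y,F_1)$. This group is killed by each $\phi$, because $H^1(V\setminus Y,\cO)=0$ by Scheja's theorem \cite{Sch}. So $\phi$ times the section lifts to $F$ on $V\setminus Y$, and then on $V$ since $F$ is reflexive. We conclude that $\cJ_1\cJ^k\cT=0$.

The subsheaves $\cJ_1\cJ^kF_2^{**}\subset F_2$ form a bounded set by Theorem \ref{thm:toma}(1). So do their preimages $F'\subset F$, which are extensions of them by $F_1$. Since $F'$ and $F$ agree outside codimension two, $F=F'^{**}$.
\end{proof}

\section{Corollaries}

In this section $X$ is a compact connected K\"ahler manifold of dimension $n\ge2$.

\subsection{Semistable sheaves}

\begin{Cor}\label{cor:semistable}
Let $\mathcal K$ be a compact subset of the K\"ahler cone of $X$. Consider the torsion-free sheaves that are slope semistable with respect to some class in $\mathcal K$.
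\begin{enumerate}
\item Those with a given Chern character form a bounded set.
\item The reflexive ones with given rank, $c_1$ and $c_2$ form a bounded set. In particular their higher Chern classes take only finitely many values in rational cohomology.
\end{enumerate}
\end{Cor}

\begin{proof}
Locally on the K\"ahler cone, choose representing K\"ahler forms that depend affinely on the class. Let $S\subset H^{1,1}(X,\C)$ be the tube over such an open set, and let $\omega_s$ represent $\operatorname{Re}s$. Apply Theorems \ref{thm:main} and \ref{thm:reflexive} to $X\times S\to S$, and cover $\mathcal K$ by finitely many compact subsets of such open sets. The last assertion follows by flattening stratification.
\end{proof}

\subsection{Compactness of moduli spaces}

Fix a K\"ahler class and a Chern character of positive rank. Here semistability may be taken in the sense of slope or of Gieseker. The latter is defined by the lexicographic order on $(\deg_{n-1},\dots,\deg_0)/\deg_n$ and implies the former. Both are Zariski open in flat families \cite{Tom21}.

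\begin{Cor}
The semistable torsion-free sheaves with the given Chern character are exactly the fibres, over a compact set, of one flat family parametrized by a finite disjoint union of complex manifolds. If all of them are stable, their moduli space is compact.
\end{Cor}

\begin{proof}
By Corollary \ref{cor:semistable}, these sheaves occur among the fibres of a coherent sheaf on $X\times T$ over a compact subset of $T$. We use induction on $\dim T$. After resolving singularities and treating the components separately, we may assume that $T$ is smooth and connected. The non-flat locus is dealt with by induction.

Suppose one of our sheaves occurs over the flat locus. Then the general fibre is semistable with the given Chern character. Toma's extension of Langton's theorem \cite[Theorem 4.1]{Tom20} provides a proper modification $T'\to T$ and a flat family over $T'$ with two properties. It agrees with the given family over the flat semistable locus, and all its fibres over the preimage of the compact set are semistable. This proves the first assertion.

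If all the sheaves are stable, they form an open subspace of the moduli space of simple sheaves \cite{KO}. It is Hausdorff, because a non-zero morphism between two of them is an isomorphism. By the first assertion it is the continuous image of a compact set.
\end{proof}

\end{document}
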